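\documentclass[11pt,leqno]{article}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\bA}{\mathsf{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}

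\title{Effective Diophantine approximation on $\Gm$,\\ uniformly in the number field and in the place}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The basic effective theorem on the multiplicative group, recently revisited by Calegari, Dimitrov, and Tang, bounds the height of the solutions $\gamma\in\Gamma$ of $|1-A\gamma|_v\le H(\gamma)^{-\varepsilon}$ by $C(K,v,\Gamma,\varepsilon)(1+h(A))$. At a finite place, the known values of $C$ are essentially linear in the norm $Nv$. We replace $Nv/\varepsilon$ by $Y\log(e+Y)$, where $Y=\varepsilon^{-1}\log Nv$. This is the best possible function of $Y$. The field $K$ enters only through its degree, so the bound is uniform over all algebraic numbers $A$ of bounded degree. The proof takes its zero estimate from parabolic vector bundles. It avoids the discriminant of $K$ by using all conjugates of $A\gamma$ at once, linked by a rational integer that approximates a local trace. We give two applications in which the field varies: to the prime powers dividing polynomial values, and to prime factors of Lucas numbers with absolute constants.
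\end{abstract}

\section{The dependence on the field and on the place.}\label{sec:intro}

Let $h$ be the absolute logarithmic Weil height and $H=\exp(h)$. For a finite place $v$ of a number field, let $Nv$ be the cardinality of the residue field. Calegari, Dimitrov, and Tang \cite[Theorem~1.1]{CDT} outline a new proof of the following theorem of Baker \cite{Baker} and Yu \cite{Yu1}. Given a number field $K$, a place $v$, a finitely generated group $\Gamma<K^\times$, and $\varepsilon>0$, there is an effective $C(K,v,\Gamma,\varepsilon)$ such that, for $A\in K^\times$ and $\gamma\in\Gamma$,
\[
|1-A\gamma|_v\le H(\gamma)^{-\varepsilon}\quad\Longrightarrow\quad h(\gamma)\le C(K,v,\Gamma,\varepsilon)(1+h(A)).
\]
At an Archimedean place, Baker's theory already gives a constant that involves $K$ and $v$ only through $[K:\Q]$. Our result concerns the finite places.

\begin{theorem}\label{thm:main}
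For every $d\ge1$ there is an effectively computable $c(d)$ with the following property. Let there be given:
\begin{itemize}
\item a number field $K$ of degree at most $d$;
\item a nonempty finite set $S$ of finite places of $K$;
\item a subgroup $\Gamma<K^\times$ generated, up to roots of unity, by $\xi_1,\dots,\xi_t$;
\item a number $\varepsilon\in(0,1]$.
\end{itemize}
Put $Y=\varepsilon^{-1}\sum_{v\in S}\log Nv$. If $A\in K^\times$ and $\gamma\in\Gamma$ satisfy
\begin{equation}\label{eq:hyp}
\prod_{v\in S}\min(1,|1-A\gamma|_v)\le H(\gamma)^{-\varepsilon},
\end{equation}
then
\begin{equation}\label{eq:main}
h(\gamma)\le c(d)^{t+1}\,Y\log(e+Y)\,\prod_{i=1}^t(1+h(\xi_i))\cdot(1+h(A)).
\end{equation}
\end{theorem}

In particular, we may fix $\Gamma$ and let $A$ run over all algebraic numbers of bounded degree, with $K$ and $S$ depending on $A$. The theorem follows from an estimate for $p$-adic logarithmic forms in which neither the prime nor the discriminant appears.

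\begin{theorem}\label{thm:forms}
Let $K$ have degree at most $d$, let $\alpha_1,\dots,\alpha_t\in K^\times$, and put $\Omega=\prod_i(1+h(\alpha_i))$. Suppose that $\gamma=\alpha_1^{b_1}\cdots\alpha_t^{b_t}$, with $b_i\in\Z$, is not a root of unity. Then, for an effectively computable $c(d)$ and every finite place $v$ of $K$,
\[
\ord_v(\gamma-1)\le c(d)^t\,\Omega\,\log\bigl(e+h(\gamma)/\Omega\bigr).
\]
\end{theorem}

Here is what was known. The estimates of Yu \cite{Yu2} have the same product of heights, and they too involve the field only through its degree. They carry in addition a factor $Nv$, up to powers of $\log Nv$. This factor is the cost of passing to principal units, and it is also present in the Thue--Siegel approach of Bombieri and Cohen \cite{BC}. For a single rational or quadratic number, Stewart \cite{Stewart} saved a factor $\exp(c\log p/\log\log p)$ by inserting auxiliary logarithms.

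The work closest to ours is a recent preprint of Zhang \cite{Zhang}, which we know through Pasten's account, and its refinement by Pasten \cite{Pasten}. For coprime positive integers $a+b=c$ with radical $R$, Pasten proves $\log c\le R^{O(1/\log\log R)}$. The idea we take from there is to multiply approximate roots of $\gamma$ by \emph{correction factors}. These are integers slightly smaller than the modulus, found by the box principle. To use this idea for Theorem~\ref{thm:main} we need two further things.

The first is a Liouville inequality for approximate roots whose error term stays bounded as the modulus grows. We prove it in \S\S~\ref{sec:aux}--\ref{sec:liouville}, using an interpolation determinant in the manner of Laurent \cite{Laurent}. The second is a supply of correction factors that does not depend on the field. Counting them in $\cO_K$ would lose the square root of the discriminant, which for $K=\Q(A)$ can be exponential in $h(A)$. A rational integer, on the other hand, contributes to the height at all $d$ embeddings, while $\gamma$ may be close to $1$ at only one place above $p$. In \S~\ref{sec:conclusion} we let a rational integer approximate a local trace, and we interpolate at products of all the conjugates of $\gamma$. Then every place above $p$ of the Galois closure contributes. Conjugate interpolation centers were used for a similar purpose, in an ineffective Archimedean setting, by Chudnovsky \cite{Chud}.

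\begin{remark}
The function $Y\log(e+Y)$ in \eqref{eq:main} cannot be lowered. Take $\Gamma=2^{\Z}$, $A=1$, $S=\{3\}$, and $\gamma=4^{3^k}$, and choose $\varepsilon$ to give equality in \eqref{eq:hyp}. Then $Y=h(\gamma)/(k+1)$, so $h(\gamma)\asymp Y\log Y$. For fixed $\varepsilon$, the dependence on $S$ is sharp up to the factor $\log Y$. Indeed, with $\gamma=2^n$ for $n\ge2$, $\varepsilon=1/2$, and $S$ the set of primes dividing $2^n-1$, we have $h(\gamma)\ge Y/2$.

For fixed $K$ and $\varepsilon$, the $abc$ conjecture predicts a bound linear in the \emph{sum} of $Y$, $h(A)$, and the $h(\xi_i)$. We do not prove this, and the product of heights in \eqref{eq:main} is the classical one. Our $c(d)$ also grows much faster with $d$ than Yu's constant.
\end{remark}

\subsection{Notation.}
The absolute values $|\cdot|_w$ of a number field $F$ are normalized as in \cite{BG}, so that the product formula holds and $h(x)=\sum_w\log^+|x|_w$. Thus $\sum_w\bigl|\log|x|_w\bigr|=2h(x)$ for $x\ne0$. The valuation $\ord_v$ has value group $\Z$. For an integer vector $l$, we write $\|l\|$ for the maximum norm and $|l|$ for the sum of the entries. The dependence of implied constants is stated in each section.

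\section{Auxiliary polynomials with a thin Newton polytope.}\label{sec:aux}

\subsection{The statement.}
Fix an integer $r\ge1$ and a set $J$ of integers in $(-r,r)$ that are pairwise incongruent modulo $r$. Let $V=\C^n$, with basis $(\mathbf e_\nu)$. Each index $\nu$ is given a \emph{label} $j(\nu)\in J$ and an \emph{order} $i(\nu)\in\Z_{\ge0}$. Put $\theta_\nu=j(\nu)/r$, and let $V_j$ be the span of the $\mathbf e_\nu$ with label $j$. A subspace of $V$ is \emph{graded} if it is the sum of its intersections with the $V_j$. A matrix is \emph{block diagonal} if it preserves every $V_j$.

Fix also a nonempty finite set $B$, integers $L,q\ge1$, and integers $\delta_b\in[0,L]$ for $b\in B$. Put
\[
u_b=\frac{2L-\delta_b}{q},\qquad u=\sum_{b\in B}u_b.
\]
A \emph{configuration} $(a,z)$ consists of vectors $a_b\in V$ and points $z_b\in\C^\times$ for $b\in B$. The points need not be distinct, and we write $B(\omega)=\{b:z_b=\omega\}$. Call a subspace $\cX\subset\C^B$ \emph{split} if it is the sum of its intersections with the spaces $\C^{B(\omega)}$. Let $\pr_j:\C^B\to V_j$ send the $b$-th basis vector to the $V_j$-component of $a_b$. The configuration is \emph{$\kappa$-spread} if
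\begin{equation}\label{eq:spread}
\sum_{j\in J}\dim\pr_j(\cX)\ge\kappa\dim\cX\qquad\text{for every split }\cX.
\end{equation}

\begin{proposition}\label{prop:aux}
Let $(a,z)$ be $\kappa$-spread, where $2\le\kappa\le r$ and $q\ge2Lr/\kappa$. For a sequence of real numbers $\Xi\to\infty$, there are Laurent polynomials $G\in\Z[\bA_{b\nu},Z_b^{\pm1}]$ with $G(a,z)\ne0$ and the following properties.
\begin{enumerate}
\item[(1)] $G$ is homogeneous of degree $E_b=u_b\Xi+o(\Xi)$ in each vector $\bA_b=(\bA_{b\nu})_\nu$. It is also homogeneous, of some degree $e_\nu$, in each family $(\bA_{b\nu})_b$.
\item[(2)] The sum of the absolute values of its coefficients is at most $n^{25u\Xi}$.
\item[(3)] There are real numbers $\chi_b$ such that every monomial $\prod_b\bA_b^{y^{(b)}}Z_b^{k_b}$ of $G$ satisfies
\[
k_b+\theta\cdot y^{(b)}\ge\chi_b\quad(b\in B),\qquad
\sum_b\bigl(k_b+\theta\cdot y^{(b)}-\chi_b\bigr)\le u\Xi/r.
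\]
\item[(4)] Let $\sim$ be an equivalence relation on $B$. Over any field of characteristic zero, put
\[
\bA_b(T)=\sum_{b'\sim b}c_{bb'}T^{\delta_{b'}}f_{b'},\qquad Z_b(T)=\omega_b+T^q\zeta_b,
\]
where the scalars $c_{bb'},\zeta_b$ and the vectors $f_{b'}$ are arbitrary, and $\omega_b\ne0$ depends only on the class of $b$. Then, uniformly in these data,
\[
\ord_{T=0}G(\bA(T),Z(T))\ge\Xi\sum_b\delta_bu_b-o(\Xi).
\]
\item[(5)] We have $G(Ua,z)=G(a,z)$ for every block diagonal $U$ such that $U-1$ has nonzero entries only in positions $(\nu,\nu')$ with $i(\nu')>i(\nu)$.
\end{enumerate}
\end{proposition}

Note that $u_b\le\kappa/r\le1$. Taking $\cX=\C^B$ in \eqref{eq:spread} gives $n\ge2|B|$. Taking for $\cX$ the kernel of $\C^{B(\omega)}\to V$ shows that the vectors $a_b$ with $b\in B(\omega)$ are linearly independent.

In this section the symbols $O$ and $o$ may depend on all the fixed data. This does not affect effectivity, since only the limit $\Xi\to\infty$ is used later.

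\subsection{A zero estimate.}
For a large integer $D$, the letter $y$ will run over $\{y\in\Z_{\ge0}^n:|y|=D\}$. For each point $\omega$ of the configuration, choose $g_\omega\in\mathrm{GL}_n(\C)$ having the $a_b$ with $b\in B(\omega)$ among its columns. Write $y_b$ for the entry of $y$ in the position of the column $a_b$. For a form $P(X,Z)$ of degree $D$ in $X=(X_1,\dots,X_n)$, define $P_{\omega,y}$ by $P(g_\omega X,Z)=\sum_yP_{\omega,y}(Z)X^y$.

\begin{lemma}\label{lem:zero}
After applying one invertible block diagonal matrix to all the $a_b$, we can find rational numbers $\tau_\nu\in[0,1/r]$ with $\sum_\nu\tau_\nu=u$ and the following property. Let $\eta\in(0,1]$ be rational, and let $\cP$ be spanned by the monomials
\begin{equation}\label{eq:columns}
X^yZ^k,\qquad k\in\Z,\quad 0\le k+\theta\cdot y\le\tau\cdot y+\eta D.
\end{equation}
Then, for all large $D$, the map $P\mapsto(P_{\omega,y})$ is a surjection
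\begin{equation}\label{eq:onto}
\cP\longrightarrow\bigoplus_\omega\bigoplus_y\C[Z^{\pm1}]\big/(Z-\omega)^{\sum_{b\in B(\omega)}\lceil u_by_b\rceil}.
\end{equation}
\end{lemma}

\begin{proof}
For $s>0$, let $F_\omega^s$ be the span of the $a_b$ with $b\in B(\omega)$ and $u_b\ge s$. For a graded subspace $V'$, put
\[
\wt(V')=\sum_\omega\int_0^\infty\dim(V'\cap F_\omega^s)\,ds.
\]
Then $\wt(V)=u$. Let $\cX$ be the sum of the preimages of $V'$ in the spaces $\C^{B(\omega)}$. Since $\pr_j(\cX)\subset V'\cap V_j$, condition \eqref{eq:spread} gives
\[
\wt(V')\le\frac{2L}{q}\dim\cX\le\frac{\dim V'}{r}.
\]
Build a chain of graded subspaces $0=V^0\subsetneq V^1\subsetneq\cdots$ ending in $V$, choosing each $V^i$ to maximize
\[
\tau^{(i)}=\frac{\wt(V^i)-\wt(V^{i-1})}{\dim V^i-\dim V^{i-1}}.
\]
These ratios do not increase, so they lie in $[0,1/r]$. For the induced filtrations, every graded subspace of $V^i/V^{i-1}$ has weight at most $\tau^{(i)}$ times its dimension. After a block diagonal change, each $V^i$ is spanned by basis vectors. Put $\tau_\nu=\tau^{(i)}$ for $\mathbf e_\nu\in V^i\smallsetminus V^{i-1}$.

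Let $\varphi:C\to\mathbf P^1$ be the Galois cover of smooth projective curves obtained by adjoining roots of $Z$ and of the $Z-\omega$. We take these roots of an order divisible by $r$ and by the denominators of $u_b,\tau_\nu,\eta$. All degrees and lengths on $C$ will be divided by $\deg\varphi$. Let $\cV_0\subset V\otimes\C(C)$ be the trivial bundle with frame $(Z^{\theta_\nu}\mathbf e_\nu)$. Enlarge it to a bundle $\cV$ by adjoining, at the points above each $\omega$, the local sections $(Z-\omega)^{-u_b}a_b$ for $b\in B(\omega)$.

Any two flags have a common adapted basis. Hence the subquotient of $\cV$ defined by $V^i/V^{i-1}$ is the bundle built in the same way from the induced filtrations. We claim that all its subbundles have slope at most $\tau^{(i)}$. In proving this we write $V$ and $\cV$ for these subquotients.

It suffices to treat the maximal destabilizing subbundle $\cW$. It is Galois invariant, so its generic fibre is defined over $\C(Z)$. Thus $\cW_0=\cW\cap\cV_0$ is pulled back from a subbundle $\bigoplus_l\cO(-m_l)$ of the trivial bundle on the line with coordinate $Z^{1/r}$. With $m=\sum m_l$, we have $\deg\cW_0=-m/r$. The $l$-th summand is spanned by a polynomial of degree $m_l$ in $Z^{1/r}$ whose coefficients are constant combinations of the frame. So the smallest space of constant combinations whose $\C(C)$-span contains $\cW$ has dimension at most $\rk\cW+m$.

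This space is invariant under $Z^{1/r}\mapsto e^{2\pi i/r}Z^{1/r}$, and the labels are distinct modulo $r$. Hence it equals $\bigoplus_jZ^{j/r}(V'\cap V_j)$ for a graded subspace $V'$. The quotient $\cW/\cW_0$ embeds in the corresponding quotient for $V'\otimes\C(C)$, whose length is $\wt(V')$. Therefore
\[
\deg\cW\le-m/r+\tau^{(i)}(\rk\cW+m)\le\tau^{(i)}\rk\cW,
\]
as claimed.

Return to the full bundles $\cV_0\subset\cV$. Shrink both above $\infty$ by multiplying the $\nu$-th frame vector by $Z^{-\tau_\nu-\eta}$, and let $\cE_0\supset\cE$ be the duals of the resulting bundles. By the claim, every nonzero subbundle of $\cE^\vee$ has negative degree. A vector bundle on a smooth complex projective curve is ample if all its nonzero quotient bundles have positive degree \cite[Theorem~2.4]{Hartshorne}. Thus $\cE$ is ample. With the fixed divisor $R=|B|\sum_\omega\varphi^*[\omega]$, Serre vanishing gives $H^1(C,(\Sym^D\cE)(-R))=0$ for large $D$.

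Consequently $H^0(C,\Sym^D\cE_0)$ surjects onto the sections of $\Sym^D\cE_0/(\Sym^D\cE)(-R)$. The same holds for Galois invariants, by averaging. The invariant sections of $\Sym^D\cE_0$ form the space $\cP$. Above $\omega$, the subsheaf $(\Sym^D\cE)(-R)$ is defined by $\ord_\omega P_{\omega,y}\ge|B|+\sum_{b\in B(\omega)}u_by_b$. This proves that \eqref{eq:onto} is onto.
\end{proof}

\subsection{The determinant.}
Until the last step of the proof, we work with the transformed configuration of Lemma~\ref{lem:zero}. Let $N$ be the number of vectors $y$, and put $\Xi=ND^2/(n(n+1))$. As $D\to\infty$, the moments of a simplex give, for fixed $\lambda,\mu\in\R^n$,
\begin{equation}\label{eq:moments}
\sum_y\lambda\cdot y=\frac{ND}{n}\sum_\nu\lambda_\nu,\qquad
\sum_y(\lambda\cdot y)(\mu\cdot y)=\Xi\Bigl(\sum_\nu\lambda_\nu\sum_\nu\mu_\nu+\lambda\cdot\mu\Bigr)+o(\Xi).
\end{equation}

For each $b$, let $g_b$ be an invertible matrix with first column $\bA_b$. Form a matrix whose columns are indexed by the monomials $P$ in \eqref{eq:columns}, and whose rows are indexed by the triples $(b,y,i)$ with $0\le i<u_by_1$. The entry is
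\[
\text{the coefficient of }X^y\lambda^i\text{ in }P\bigl(g_bX,Z_b(1+\lambda)\bigr).
\]
There are $u_bND/n+O(N)$ rows belonging to $b$. The number of columns exceeds the number of rows by $\eta ND+O(N)$. Take a maximal minor, divide it by
\[
\prod_b(\det g_b)^{\beta_b},\qquad\text{where }\ \beta_b=\sum_y\lceil u_by_1\rceil y_2=u_b\Xi+o(\Xi),
\]
and call the result $\Delta$.

Replace $g_b$ by $g_b\left(\begin{smallmatrix}x&*\\0&g'\end{smallmatrix}\right)$, with $x$ a scalar. The rows belonging to $b$ undergo a transformation that is block triangular with respect to $y_1$. Its determinant is $x^{E_b}(x\det g')^{\beta_b}$, where
\[
E_b=\sum_y\lceil u_by_1\rceil(y_1-y_2)=u_b\Xi+o(\Xi).
\]
So $\Delta$ depends on $g_b$ only through $\bA_b$, and is homogeneous of degree $E_b$ in it. It is regular on $\bA_b\ne0$, hence polynomial in $\bA_b$, since $n\ge2$. Choosing $g_b\in\mathrm{SL}_n(\Z[\bA_b,\bA_{b1}^{-1}])$ shows that its coefficients are integers. Order $B$, and define
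\begin{equation}\label{eq:G}
G_0=\frac{\Delta}{\prod_{b<b'}(Z_b-Z_{b'})^{\beta_{bb'}}},\qquad
\beta_{bb'}=\sum_y\lceil u_by_1\rceil\lceil u_{b'}y_2\rceil=u_bu_{b'}\Xi+o(\Xi).
\end{equation}

Suppose that the $\bA_b$ with $b$ in a subset $B'$ are linearly independent. We may then take the corresponding $g_b$ to be column permutations of a single matrix $g$. Write $P(gX,Z)=\sum P_y(Z)X^y$. The rows belonging to $B'$ are, up to powers of $Z_b$, the Taylor coefficients of $P_y$ at $Z_b$ of order less than $\lceil u_by_b\rceil$. They arise from the coefficients of the remainder of $P_y$ modulo $\prod_{b\in B'}(Z-Z_b)^{\lceil u_by_b\rceil}$ through a confluent Vandermonde matrix. Up to sign and a monomial, the product over $y$ of these Vandermonde determinants is the part of the denominator in \eqref{eq:G} with $b,b'\in B'$.

Taking $B'$ to be a pair shows that $G_0\in\Z[\bA,Z^{\pm1}]$. Taking for $B'$ each of the sets $B(\omega)$ shows that $G_0(a,z)$ is a nonzero multiple of the corresponding minor of \eqref{eq:onto}. By Lemma~\ref{lem:zero}, we may choose the minor so that $G_0(a,z)\ne0$.

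\subsection{Proof of Proposition~\ref{prop:aux}.}
We fix a sufficiently small $\eta$ and let $D\to\infty$.

\medskip\noindent\emph{The Newton polytope.}
Give the column $X^yZ^k$ the value $k+\theta\cdot y$. For $\varrho>0$, replace $(g_b,Z_b)$ by $(\mathrm{diag}(\varrho^{\theta_\nu})g_b,\varrho Z_b)$. Each entry in a row belonging to $b$ is multiplied by $\varrho$ raised to the value of its column. Now expand the determinant. For each monomial of $\Delta$ there is an assignment of the chosen columns to the rows such that $k_b+\theta\cdot y^{(b)}+\beta_b\sum_\nu\theta_\nu$ is the total value of the columns assigned to $b$.

The values are nonnegative, and each interval $[i,i+1)$ contains at most $N$ of them. So the total for $b$ is at least
\[
\frac{(u_bND/n)^2}{2N}-o(\Xi)\ge\tfrac12u_b^2\Xi-o(\Xi).
\]
Define $\chi_b$ to be the right side minus $\beta_b\sum_\nu\theta_\nu$. The lower bounds in (3) then hold for $\Delta$. They pass to $G_0$, because the least exponent of $Z_b$ in the denominator of \eqref{eq:G} is zero.

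By \eqref{eq:moments}, the total value of all columns is $\frac12\Xi(u^2+\sum\tau_\nu^2+O(\eta))+o(\Xi)$. The denominator in \eqref{eq:G} is homogeneous of degree $\frac12\Xi(u^2-\sum u_b^2)+o(\Xi)$. Hence, for $G_0$, the sum in (3) is at most $\frac12\Xi(\sum\tau_\nu^2+O(\eta))+o(\Xi)$. Since $\sum\tau_\nu^2\le u/r$, this proves (3) for $G_0$.

\medskip\noindent\emph{The size.}
Suppose that $|Z_b|=1$ and that each $\bA_b$ has Euclidean norm $1$, and take $g_b$ unitary. Let $M(y)=D!/\prod_\nu y_\nu!$. The monomials $M(y)^{1/2}X^y$ are orthonormal for a unitarily invariant inner product. So the entry in row $(b,y,i)$ and column $X^{y'}Z^k$ is at most $(M(y)/M(y'))^{1/2}\bigl|\binom ki\bigr|$ in absolute value.

By symmetry, the sum of $\log M(y)$ over the rows is $(uD/n)\sum_y\log M(y)+o(\Xi)$. The sum over all columns is at least as large, up to $o(\Xi)$. The omitted columns contribute $O(\eta\Xi)+o(\Xi)$, since $M(y)\le n^D$. So the square roots contribute at most $\exp(O(\eta\Xi)+o(\Xi))$ to each term of the determinant.

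Next, $|k|\le3D$. Comparison with $(1-\lambda)^{-3D}$ at $\lambda=1/n$ gives $\bigl|\binom ki\bigr|\le n^ie^{6D/n}$. The sum of $i$ over the rows is $\Xi\sum u_b^2+o(\Xi)\le u\Xi+o(\Xi)$, and the sum of $6D/n$ is at most $9u\Xi+o(\Xi)$. The determinant has $e^{o(\Xi)}$ terms. Thus
\[
\log|\Delta|\le u\Xi(\log n+10).
\]

For fixed $\bA$, the Laurent polynomials $G_0$ and $\Delta$ have the same Mahler measure in $Z$. By (3), $G_0$ is a monomial times a polynomial in $Z$ of total degree at most $u\Xi/r+2\sum E_b\le4u\Xi$. The length of a polynomial of total degree $\delta$ in $|B|$ variables is at most $(|B|+1)^\delta$ times its Mahler measure. As $|B|+1\le n$, we obtain
\begin{equation}\label{eq:size}
|G_0(\bA,Z)|\le e^{u\Xi(5\log n+10)}\prod_b\|\bA_b\|_2^{E_b}\qquad\text{when all }|Z_b|=1.
\end{equation}

\medskip\noindent\emph{The order of vanishing.}
Property (4) asserts polynomial identities in the parameters, so we may take these to be generic complex numbers. Fix a class $B'$, and put $\sigma=\sum_{B'}u_b$ and $\sigma_2=\sum_{B'}u_b^2$. Complete $(f_b)_{b\in B'}$ to a basis of $V$, with coordinates $W$. Let $\mathbf u\in\R^n$ consist of the $u_b$, $b\in B'$, followed by zeros. For $b\in B'$ we may take
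\[
g_b=f\cdot\mathrm{diag}(T^{2L-q\mathbf u_\nu})\cdot g_b',
\]
where $f$ is the matrix of the basis and $g_b'$ is constant and invertible. Then $\ord\det g_b=2Ln-q\sigma$.

Expand each column monomial as a series in the monomials $W^{y'}(Z-\omega_b)^{i'}$. The row $(b,y,i)$, applied to such a monomial, has order at least
\[
2LD+q(i'-\mathbf u\cdot y')-qi.
\]
Over any set of distinct pairs $(y',i')$, the sum of $i'-\mathbf u\cdot y'$ is at least
\[
-\tfrac12\sum_y(\mathbf u\cdot y)^2-o(\Xi)=-\tfrac12(\sigma^2+\sigma_2)\Xi-o(\Xi).
\]
The number of rows belonging to $B'$, multiplied by $D$, is $(n+1)\sigma\Xi+o(\Xi)$. The sum of $i$ over these rows is $\sigma_2\Xi+o(\Xi)$. By the Cauchy--Binet formula, every maximal minor of these rows has order at least
\[
\bigl(2L(n+1)\sigma-\tfrac q2(\sigma^2+\sigma_2)-q\sigma_2\bigr)\Xi-o(\Xi).
\]
Up to $o(\Xi)$, the powers of $\det g_b$ remove $\sigma(2Ln-q\sigma)\Xi$ from this, and the factors $Z_b-Z_{b'}$ within $B'$ remove $\frac q2(\sigma^2-\sigma_2)\Xi$. What remains is
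\[
(2L\sigma-q\sigma_2)\Xi=\Xi\sum_{b\in B'}\delta_bu_b.
\]
The factors $Z_b-Z_{b'}$ between different classes have order zero. Laplace expansion along the classes now gives (4) for $G_0$.

\medskip\noindent\emph{The choice of $G$.}
Return to the original configuration. For a block diagonal matrix $\mathsf H$ with indeterminate entries, expand
\[
G_0(\mathsf H\bA,Z)=\sum_\mu\mathsf H^\mu G_\mu(\bA,Z)
\]
in monomials in those entries. Some $G_\mu(a,z)$ is nonzero, because $G_0$ does not vanish at the transformed configuration. Each $G_\mu$ has integer coefficients and inherits (3), (4), and the degrees $E_b$. It is homogeneous in $(\bA_{b\nu})_b$, of degree $e_\nu$ equal to the degree of $\mathsf H^\mu$ in the $\nu$-th column of $\mathsf H$. This gives (1).

When all variables have absolute value $1$, we have $\|\mathsf H\bA_b\|_2\le n^{3/2}$. By \eqref{eq:size} and Cauchy's inequality, the coefficients of $G_\mu$ are at most $e^{u\Xi(7\log n+10)}$. There are $e^{o(\Xi)}$ of them, and (2) follows.

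Among the $G_\mu$ that do not vanish at $(a,z)$, let $G$ be one with the largest weight $\sum_\nu i(\nu)e_\nu$. For $U$ as in (5), the polynomial $G(U\bA,Z)$ is a coefficient of $G_0(\mathsf HU\bA,Z)$, so it lies in the span of the $G_\mu$. The difference $G(U\bA,Z)-G(\bA,Z)$ involves only monomials of larger weight. It is therefore a combination of $G_\mu$ of larger weight, and these vanish at $(a,z)$. This proves (5). \qed

\section{A Liouville inequality for approximate roots.}\label{sec:liouville}

\subsection{The statement.}
If two distinct integers in $[1,M]$ are congruent modulo $Q$, then $Q\le M$. The next result extends this, with a bounded loss, to congruences among numbers $x_{ji}$ that may have very large height. What is required instead is that $x_{ji}$ has about the size of $z_i^{j/r}$ at every place, and that the $z_i$ satisfy congruences to a high power of the modulus. For $l\in\Z^k$ and $x=(x_0,\dots,x_k)$, we write $x^l=x_1^{l_1}\cdots x_k^{l_k}$.

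\begin{proposition}\label{prop:liouville}
For integers $k\ge0$ and $s\ge1$ there is an effective $c_1=c_1(k,s)$ with the following property. Let $F$ be a number field and $r$ a positive integer. Let $J$ be a set of $m\ge c_1$ integers in $(-r,r)$, pairwise incongruent modulo $r$. Let $z$ and $x_j$, for $j\in J$, be points of $(F^\times)^{k+1}$ satisfying one of these conditions:
\begin{enumerate}
\item[(a)] $k=0$, and $z_0$ is not a root of unity;
\item[(b)] $z_0=1$, we have $z^l\ne1$ for $0<\|l\|<c_1$, and no value of $x_{j0}$ occurs for more than $m/c_1$ indices $j$.
\end{enumerate}
Let $M_w>0$ and $\eta_w\ge0$, equal to $1$ and $0$ at almost all places, satisfy for all $j$ and $w$
\begin{equation}\label{eq:sizes}
|x_{j0}|_w\le M_w|z_0|_w^{j/r},\qquad
\Bigl|\log|x_{ji}|_w-\frac jr\log|z_i|_w\Bigr|\le\eta_w\quad(1\le i\le k).
\end{equation}
Let $q\ge c_1(r/m)\log m$ be an integer, and let $\Sigma$ be a finite set of finite places at which $M_w=|z_0|_w=1$. Suppose that for each $w\in\Sigma$ we have an element $\varpi_w\in F_w$ with $0<|\varpi_w|_w<1$, and a Laurent polynomial $P_w=\sum_{\|l\|\le s}p_{w,l}X^l$ over $F_w$ in $X_1,\dots,X_k$, such that
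\begin{equation}\label{eq:cong}
|x_{j0}-P_w(x_j)|_w\le|\varpi_w|_w,\qquad
|p_{w,l}x_j^l|_w\le1,\qquad
|z^l-z_0|_w\le|\varpi_w|_w^q
\end{equation}
for all $j\in J$ and all $l$ with $p_{w,l}\ne0$. Then
\begin{equation}\label{eq:liouville}
\sum_{w\in\Sigma}\log|\varpi_w|_w^{-1}\le\sum_w\log M_w+c_1\Bigl(1+\sum_w\eta_w+\frac{\max_ih(z_i)}{r}\Bigr).
\end{equation}
\end{proposition}

The coefficient of $\sum_w\log M_w$ is exactly $1$, and this is what \S~\ref{sec:conclusion} needs. The proposition stays true when $c_1$ is increased. In its proof, the constants implied by $\ll$ and $O$ are effective and depend only on $k$ and $s$. We choose $c_1$ large compared with them.

Put $I=\lceil\log m\rceil$ and $L=2^{k+6}I$, and let
\[
B=\{b=(b_0,l)\in\Z\times\Z^k:\ 0\le b_0\le L,\ \|l\|\le s(L-b_0)\},\qquad\delta_b=b_0.
\]
The elements with $L/4\le b_0\le L/2$ form a proportion at least $2^{-k-2}$ of $B$, so the mean of $b_0$ is at least $4I$. The weights $u_b$ lie within a factor $2$ of one another. Hence
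\begin{equation}\label{eq:mean}
\sum_b b_0u_b\ge2Iu.
\end{equation}
The indices $\nu$ are the pairs $(j,\alpha)$ with $j\in J$, $\alpha\in\Z_{\ge0}^{k+1}$, and $|\alpha|<I$. Such a pair has label $j$ and order $\alpha_0$. Thus $\log n\ll I$. Embed $F$ in $\C$, and define a configuration by
\begin{equation}\label{eq:config}
z_b=z_0^{b_0}z^l,\qquad
a_{b\nu}=\text{the coefficient of }Y^\alpha\text{ in }(x_{j0}+Y_0)^{b_0}\prod_{i=1}^k\bigl(x_{ji}(1+Y_i)\bigr)^{l_i}.
\end{equation}

\subsection{A Wronskian argument.}

\begin{lemma}\label{lem:spread}
The configuration \eqref{eq:config} is $\kappa$-spread for some $\kappa$ with $m\ll\kappa\le m$.
\end{lemma}

\begin{proof}
Identify $\C^B$ with the Laurent polynomials in $X_0,\dots,X_k$ supported on $B$. Then $\pr_j$ takes the jet of order less than $I$ at $x_j$. Call a Laurent polynomial \emph{pure} if all its monomials take the same value at $z$. A nonzero split space $\cX$ has a basis of pure elements with distinct leading exponents for the lexicographic order.

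Cover $B$ by $O(1)$ cubes of side $I/(2k+2)$. One of them contains the leading exponents $b^{(1)},\dots,b^{(N)}$ of $N\gg\dim\cX$ basis elements $f_1,\dots,f_N$. Polynomials of degree at most $I/(2k+2)$ in each variable interpolate any function on the lattice points of this cube. So there are $\alpha^{(1)},\dots,\alpha^{(N)}$ with $|\alpha^{(i)}|\le I/2$ and $\det\bigl((b^{(i')})^{\alpha^{(i)}}\bigr)\ne0$. With $\partial_i=X_i\,\partial/\partial X_i$, the Wronskian
\[
W=\det\bigl(\partial^{\alpha^{(i)}}f_{i'}\bigr)_{1\le i,i'\le N}
\]
is nonzero, as its leading term shows. It is pure. It has degree at most $NL$ in $X_0$, and its other exponents are at most $NsL$ in absolute value.

Call $j$ \emph{bad} if $\dim\p_j(\cX)<N/2$, where $\p_j=\pr_j$. For bad $j$, at least $N/2$ independent combinations of the $f_i$ vanish to order $I$ at $x_j$. So $W$ vanishes there to order at least $NI/4$. In case (a), $W$ is a monomial, and no $j$ is bad.

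In case (b), write $W=(X_0-x_{j0})^gW_1$, where $W_2=W_1|_{X_0=x_{j0}}$ is nonzero. Since $z_0=1$, the exponents of $W_2$ lie in one coset of the lattice $\{l:z^l=1\}$, whose nonzero vectors have norm at least $c_1$. Take a reduced basis $\lambda_1,\lambda_2,\dots$ of this lattice. Then $W_2$ is a monomial times a polynomial of degree $O(NL/c_1)$ in the characters $X^{\lambda_i}$. These characters are part of a local coordinate system at every point of the torus. So the multiplicity of $W_2$, and hence that of $W_1$, at $x_j$ is $O(NL/c_1)$. This is at most $NI/8$ when $c_1$ is large.

Thus $g\ge NI/8$ for bad $j$, which can happen for at most $8L/I$ values of $x_{j0}$. These values account for at most $(8L/I)m/c_1\le m/2$ indices. In both cases, $\sum_j\dim\pr_j(\cX)\ge mN/4\gg m\dim\cX$.
\end{proof}

\subsection{The product formula.}
For large $c_1$ we have $2\le\kappa\le m\le r$ and $q\ge2Lr/\kappa$. Take $G$ from Proposition~\ref{prop:aux}, so that $G(a,z)\in F^\times$. Put
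\[
E'=\sum_bb_0E_b,\qquad E''=\sum_\nu\alpha_0e_\nu,\qquad E=E'-E''.
\]
We have $\sum e_\nu=\sum E_b$ and $\alpha_0<I$. So \eqref{eq:mean} gives $E\ge Iu\Xi-o(\Xi)$.

Let $\epsilon_w=[F_w:\R]/[F:\Q]$ at the Archimedean places, and $\epsilon_w=0$ elsewhere. The binomial coefficients in \eqref{eq:config} are at most $e^{O(I)}$. By \eqref{eq:sizes},
\[
|a_{b\nu}|_w\le e^{O(I)(\epsilon_w+\eta_w)}\,M_w^{b_0}\,|z_b|_w^{\theta_\nu}\,\bigl(M_w|z_0|_w^{\theta_\nu}\bigr)^{-\alpha_0}.
\]
Properties (1)--(3) of $G$ now give
\begin{equation}\label{eq:trivial}
\log|G(a,z)|_w\le E\log M_w+\mathcal R_w,
\end{equation}
where
\[
\mathcal R_w=O(Iu\Xi)(\epsilon_w+\eta_w)+\frac{u\Xi}{r}\max_b\log^+|z_b|_w
+\sum_b\chi_b\log|z_b|_w-\sum_\nu\alpha_0\theta_\nu e_\nu\log|z_0|_w.
\]
The last two terms sum to zero over all places. Hence
\begin{equation}\label{eq:sumR}
\sum_w\mathcal R_w\ll Iu\Xi\Bigl(1+\sum_w\eta_w+\frac{\max_ih(z_i)}{r}\Bigr).
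\end{equation}

We improve \eqref{eq:trivial} at a place $w\in\Sigma$. Write $\varpi=\varpi_w$ and $P=P_w$. Declare $b\sim b'$ if $|z_b/z_{b'}-1|_w\le|\varpi|_w^q$. Let $\omega_b$ be the point attached to a fixed representative of the class of $b$, and put
\[
Z_b(T)=\omega_b+(T/\varpi)^q(z_b-\omega_b).
\]
Put $y_j=(x_{j0}-P(x_j))/\varpi$ and $\tilde x_j=(x_{ji}(1+Y_i))_{1\le i\le k}$. Define $\bA_{b\nu}(T)$ to be the coefficient of $Y^\alpha$ in
\begin{equation}\label{eq:deform}
\bigl(P(\tilde x_j)+T(y_j+Y_0)\bigr)^{b_0}\,\tilde x_j^{\,l}.
\end{equation}

Expanding \eqref{eq:deform} gives a combination of the series $T^{b_0'}(y_j+Y_0)^{b_0'}\tilde x_j^{\,l'}$, with coefficients independent of $j$. Here $l'-l$ is a sum of $b_0-b_0'$ exponents of $P$. Thus $b'=(b_0',l')$ lies in $B$, and $b'\sim b$ by \eqref{eq:cong}. Property (4) therefore applies, and the function $\psi(T)=G(\bA(T),Z(T))$ vanishes at $0$ to order at least $E'-o(\Xi)$.

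On the disc $|T|_w<1$ in a complete algebraically closed extension of $F_w$, condition \eqref{eq:cong} gives $|Z_b(T)|_w=|z_b|_w$ and $|\bA_{b\nu}(T)|_w\le|x_j^l|_w$. The estimate that gave \eqref{eq:trivial} shows that $\psi$ is analytic there, with $\log|\psi|_w\le\mathcal R_w$. By the nonarchimedean Schwarz lemma,
\[
\log|\psi(\varpi)|_w\le(E'-o(\Xi))\log|\varpi|_w+\mathcal R_w.
\]

At $T=\varpi$ we have $Z_b=z_b$, and \eqref{eq:deform} is obtained from the series in \eqref{eq:config} by the substitution
\[
Y_0\longmapsto\varpi Y_0+\bigl(P(\tilde x_j)-P(x_j)\bigr).
\]
The term in parentheses is a series in $Y_1,\dots,Y_k$ without constant term. So $\bA_b(\varpi)=\mathrm{diag}(\varpi^{\alpha_0})\,Ua_b$ for a matrix $U$ over $F_w$, independent of $b$, of the shape in (5). Property (5) is a polynomial identity over $F$ in the entries of $U$, so it holds over $F_w$. Together with (1), it gives $\psi(\varpi)=\varpi^{E''}G(a,z)$. Thus
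\begin{equation}\label{eq:deep}
\log|G(a,z)|_w\le(E-o(\Xi))\log|\varpi_w|_w+\mathcal R_w\qquad(w\in\Sigma).
\end{equation}
Add \eqref{eq:deep} over $\Sigma$ and \eqref{eq:trivial} over the other places. The left side is zero, by the product formula. Using \eqref{eq:sumR}, divide by $E$ and let $\Xi\to\infty$. This proves Proposition~\ref{prop:liouville}. \qed

\section{Conclusion of the proofs of Theorems \ref{thm:main} and \ref{thm:forms}.}\label{sec:conclusion}

We may assume that $[K:\Q]=d$. All constants in this section are effective and depend only on $d$. Let $\gamma$ and $v$ be as in Theorem~\ref{thm:forms}. We may assume $\ord_v(\gamma-1)>0$. Let $p$ be the residue characteristic of $v$, and $\cO_v$ the ring of integers of $K_v$.

\subsection{Removing short relations among the conjugates.}
Let $F$ be the Galois closure of $K$, and let $\sigma_1=\mathrm{id},\dots,\sigma_d$ be the embeddings of $K$ in $F$. For $x\in K^\times$ and $\lambda\in\Z^d$, put $x^{[\lambda]}=\prod_i\sigma_i(x)^{\lambda_i}$. The Galois group permutes the standard basis $\mathbf e_1,\dots,\mathbf e_d$ of $\Z^d$, compatibly with its action on the numbers $x^{[\lambda]}$.

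For $R\ge0$, let $\Lambda_R$ be the group generated by the $\lambda$ with $\|\lambda\|\le R$ and $\gamma^{[\lambda]}=1$. It is Galois stable. Choose an integer $N\ge1$ such that $N$ times the orthogonal projection onto $\Lambda_R\otimes\Q$ maps $\Z^d$ into $\Lambda_R$. Let $\Pi$ be $N$ times the complementary projection. Then $\Pi$ is an integer matrix that commutes with the Galois action, and $\gamma^{[\Pi\mathbf e_i]}=\sigma_i(\gamma)^N$. Choose a basis $\lambda_1,\dots,\lambda_k$ of $\Pi\Z^d$, and let $s\ge1$ bound the coordinates of the $\Pi\mathbf e_i$ in this basis. Put $z_i=\gamma^{[\lambda_i]}$.

For given $R$ and $d$ there are only finitely many possible groups $\Lambda_R$. So all these choices can be bounded effectively in terms of $R$ and $d$. Let $c_1=\max(c_1(k,s),c_1(0,1))$. If $z^l=1$ with $0<\|l\|<c_1$, then $\sum l_i\lambda_i$ is a nonzero relation orthogonal to $\Lambda_R$. Its norm is at most some $R'\ge R$ that depends only on $R$ and $d$, and $\Lambda_{R'}$ has larger rank than $\Lambda_R$. Starting from $R=0$, this can happen at most $d$ times.

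We may therefore assume that $N,k,s,c_1$ and the $\|\lambda_i\|$ are all $O(1)$, and that
\begin{equation}\label{eq:norel}
z^l\ne1\qquad\text{for }0<\|l\|<c_1.
\end{equation}
For $x\in K^\times$, put $x^*=x^{[\Pi\mathbf e_1]}$. By equivariance, $x^*\in K$ and $\sigma_i(x^*)=x^{[\Pi\mathbf e_i]}$. Also $\gamma^*=\gamma^N$.

\subsection{Approximate roots.}
Let $r\ge h(\gamma)$ be a positive integer, to be chosen below. For each $i$, divide $[0,1)$ into $\lceil1+h(\alpha_i)\rceil$ equal intervals. There are at least $r/(2^t\Omega)$ integers $j\in[0,r)$ for which the vectors of fractional parts $(\{jb_i/r\})_i$ lie in the same product of intervals. For these $j$, put $\hat g_j=\prod_i\alpha_i^{\lfloor jb_i/r\rfloor}$. For any two of them, any $\lambda\in\Z^d$, and any place $w$,
\begin{equation}\label{eq:offset}
\Bigl|\log\bigl|(\hat g_j/\hat g_{j'})^{[\lambda]}\bigr|_w-\frac{j-j'}{r}\log\bigl|\gamma^{[\lambda]}\bigr|_w\Bigr|
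\le\eta_w(\lambda):=\sum_{i=1}^t\frac{\bigl|\log|\alpha_i^{[\lambda]}|_w\bigr|}{1+h(\alpha_i)}.
\end{equation}
Moreover $\sum_w\eta_w(\lambda)\le2dt\|\lambda\|$. For $\lambda=\Pi\mathbf e_1$, the same statements hold with $w$ running over the places of $K$.

Since $\gamma$ is a unit at $v$, it follows that $\ord_v(\hat g_j^*)$ takes $O(t)$ values. Keep those $j$ that give the most frequent value. Fix one of them, $j'$, and set $g_{j-j'}=\hat g_j/\hat g_{j'}$. After discarding some indices, we have elements $g_j$ indexed by a set $J_0\subset(-r,r)$ of exactly
\[
m_0=\lceil r/(c_2^t\Omega)\rceil
\]
integers, pairwise incongruent modulo $r$. Here $c_2\ge2$ is a constant. Every $g_j^*$ is a unit at $v$.

We shall apply Proposition~\ref{prop:liouville} in two ways. Since $h(z_i)\ll h(\gamma)\le r$ and $h(\gamma^N)\ll r$, we can fix $\Theta=c_3^t\ge2$, independently of $r$, such that $\log\Theta$ exceeds both
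\begin{equation}\label{eq:errors}
\sum_{w}\eta_w(\Pi\mathbf e_1)+c_1\Bigl(1+\frac{h(\gamma^N)}r\Bigr)
\quad\text{and}\quad
c_1\Bigl(1+\sum_w\sum_{i=1}^k\eta_w(\lambda_i)+\frac{\max_ih(z_i)}r\Bigr).
\end{equation}
Put $\Theta'=32c_1^2\Theta^2$. Let $Q_0$ be the least power of $p$ with $Q_0\ge\max(\Theta^d,d\Theta')$, and put $Q=Q_0^2$. Then $\ord_v(Q)\ll t$, whatever the size of $p$. Finally, take
\[
r=\lceil h(\gamma)+c_1\Theta'c_2^t\Omega\rceil,\qquad q=\lceil c_1\Theta'(r/m_0)\log m_0\rceil.
\]
Any subset of $J_0$ with $m\ge m_0/\Theta'$ elements then satisfies $m\ge c_1$ and $q\ge c_1(r/m)\log m$. Also
\[
q\le c_4^t\,\Omega\log\bigl(e+h(\gamma)/\Omega\bigr).
\]
So Theorem~\ref{thm:forms} will follow once we derive a contradiction from
\begin{equation}\label{eq:contra}
\gamma\equiv1\pmod{Q^q\cO_v}.
\end{equation}

\subsection{Correction by a local trace.}
Suppose first that at least $m_0/\Theta'$ of the $g_j^*$ lie in one class modulo $Q_0\cO_v$. Apply case (a) of Proposition~\ref{prop:liouville} over $K$ to these indices. Take $z_0=\gamma^N$, $x_{j0}=g_j^*$, $\Sigma=\{v\}$, and $\varpi_v=Q_0$. Let $P_v$ be a constant in that class, and put $M_v=1$ and $\log M_w=\eta_w(\Pi\mathbf e_1)$ for $w\ne v$. The left side of \eqref{eq:liouville} is at least $d^{-1}\log Q_0\ge\log\Theta$. The right side is at most the first number in \eqref{eq:errors}. This is a contradiction.

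We may thus assume that every class modulo $Q_0\cO_v$ contains fewer than $m_0/\Theta'$ of the $g_j^*$. Write $\Tr$ for the trace from $K_v$ to $\Q_p$. We have $\Tr(\cO_v)=p^a\Z_p$ with $p^a\le d$, because $\Tr(1)=[K_v:\Q_p]$. For $c\in\cO_v$, let $J(c)$ be the set of $j\in J_0$ for which there is an integer $\rho_j$ with
\begin{equation}\label{eq:rho}
\rho_j\equiv\Tr(c\,g_j^*)\pmod{Q\Z_p},\qquad1\le\rho_j\le Q/\Theta.
\end{equation}
Let $\mu(c)$ be the largest number of $j\in J(c)$ that share one value of $\rho_j$.

Choose $c$ at random for the Haar measure. Each $\Tr(cg_j^*)$ is uniformly distributed on $p^a\Z_p$. So $j\in J(c)$ with probability at least $1/\Theta-d/Q\ge1/(2\Theta)$. If $g_j^*\not\equiv g_{j'}^*$ modulo $Q_0\cO_v$, then $\Tr(c(g_j^*-g_{j'}^*))$ is uniformly distributed on a group containing $p^aQ_0\Z_p$. It then lies in $Q\Z_p$ with probability at most $d/Q_0\le1/\Theta'$. Counting ordered pairs, we find that $\mu(c)^2$ has mean at most $2m_0^2/\Theta'$. Hence $|J(c)|-c_1\mu(c)$ has mean at least
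\[
\frac{m_0}{2\Theta}-c_1m_0\sqrt{2/\Theta'}=\frac{m_0}{4\Theta}.
\]
Fix $c$ for which this value is attained or exceeded, and put $J=J(c)$. Then $|J|\ge m_0/\Theta'$ and $\mu(c)\le|J|/c_1$. By \eqref{eq:norel}, the points
\[
z=(1,z_1,\dots,z_k),\qquad x_j=\bigl(\rho_j,g_j^{[\lambda_1]},\dots,g_j^{[\lambda_k]}\bigr)\quad(j\in J)
\]
satisfy condition (b) of Proposition~\ref{prop:liouville} over $F$. The bounds \eqref{eq:sizes} hold with $\eta_w=\sum_i\eta_w(\lambda_i)$, with $M_w=|Q/\Theta|_w$ at the Archimedean places, and with $M_w=1$ at the finite places.

Let $\Sigma$ consist of \emph{all} the places of $F$ above $p$, and put $\varpi_w=Q$. For $w\in\Sigma$, let $\mathcal I_w$ be the set of $i$ such that $\sigma_i:K\to F_w$ induces $v$. These $\sigma_i$ extend by continuity to the $[K_v:\Q_p]$ embeddings of $K_v$ over $\Q_p$. Therefore
\[
\Tr(c\,g_j^*)=\sum_{i\in\mathcal I_w}\sigma_i(c)\,\sigma_i(g_j^*)=P_w(x_j),
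\qquad P_w=\sum_{i\in\mathcal I_w}\sigma_i(c)X^{l(i)},
\]
where $l(i)$ is the coordinate vector of $\Pi\mathbf e_i$ in the basis $\lambda_1,\dots,\lambda_k$. Each term of this sum is integral at $w$. By \eqref{eq:contra}, $z^{l(i)}=\sigma_i(\gamma)^N$ is congruent to $1$ modulo $Q^q$ at $w$. Together with \eqref{eq:rho}, this verifies \eqref{eq:cong}.

The left side of \eqref{eq:liouville} is now $\log Q$. By \eqref{eq:errors}, the right side is less than $\log(Q/\Theta)+\log\Theta$. This contradiction proves Theorem~\ref{thm:forms}. \qed

\subsection{Proof of Theorem~\ref{thm:main}.}
If $A\gamma$ is a root of unity, then $h(\gamma)=h(A)$, and \eqref{eq:main} is clear. Otherwise write $A\gamma=(\zeta A)\xi_1^{b_1}\cdots\xi_t^{b_t}$, with $\zeta$ a root of unity. Apply Theorem~\ref{thm:forms} at each $v\in S$, with $\Omega=(1+h(A))\prod_i(1+h(\xi_i))$. We have $-\log|x|_v=d^{-1}\ord_v(x)\log Nv$ and $h(A\gamma)\le h(\gamma)+\Omega$. So \eqref{eq:hyp} implies that $X=h(\gamma)/\Omega$ satisfies
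\[
X\le c(d)^{t+1}\,Y\log(e+1+X).
\]
Since $Y\ge\log2$, this gives \eqref{eq:main} with a larger $c(d)$. \qed

\section{Varying fields: Examples.}\label{sec:examples}

\subsection{Prime powers dividing polynomial values.}

\begin{corollary}
Let $f\in\Z[X]$ have degree $d\ge1$ and $f(0)\ne0$. Let $\mathcal H\ge3$ bound the absolute values of its coefficients. Let $x$ be a nonzero integer composed of the primes $p_1,\dots,p_t$, with $f(x)\ne0$. Then, for an effective $c(d)$ and every prime $p$,
\[
\ord_pf(x)\le c(d)^{t+1}\,\log p_1\cdots\log p_t\cdot\log\mathcal H\cdot\log\Bigl(e+\frac{\log|x|}{\log\mathcal H}\Bigr).
\]
\end{corollary}

\begin{proof}
Extend $\ord_p$ to $\overline\Q$. The leading coefficient of $f$, and each root $\alpha$, have height and valuation $O_d(\log\mathcal H)$. Write $\ord_p(x-\alpha)=\ord_p\alpha+\ord_p(x/\alpha-1)$. If $x/\alpha$ is a root of unity, the last term is at most $1$. Otherwise apply Theorem~\ref{thm:forms} in $\Q(\alpha)$ to the numbers $\pm1/\alpha,p_1,\dots,p_t$, noting that $\Omega\log(e+h/\Omega)$ increases with $\Omega$. Now sum over the roots.
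\end{proof}

For example, the logarithm of the radical of $f(2^n)$ is $\gg_d\log|f(2^n)|/(\log\mathcal H\log n)$, uniformly in $f$, whenever $n\ge2$ and $f(2^n)\ne0$.

\subsection{Lucas numbers.}
Let $\alpha+\beta$ and $\alpha\beta$ be nonzero coprime integers, with $\alpha/\beta$ not a root of unity. Put $u_n=(\alpha^n-\beta^n)/(\alpha-\beta)$. Stewart \cite{Stewart} showed that $u_n$ has a prime factor exceeding $n\exp(\log n/(104\log\log n))$ once $n$ passes a threshold that depends on the sequence. Jaswal \cite{Jaswal} obtained $n^{3/2-\varepsilon}$ for almost all $n$. Because Theorem~\ref{thm:forms} does not involve the quadratic field, we get one threshold for all sequences.

\begin{corollary}
There are effective absolute constants $c>0$ and $n_0$ such that, for every Lucas sequence and every $n\ge n_0$, the number $u_n$ has a prime factor at least $c\,\varphi(n)^2/\log n$. Here $\varphi$ is Euler's function.
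\end{corollary}

\begin{proof}
All constants are absolute. Take $|\alpha|\ge|\beta|$, so that $h(\alpha/\beta)=\log|\alpha|\ge\frac12\log2$. The Archimedean estimate for logarithmic forms \cite{BW} gives
\[
\log|\alpha^k-\beta^k|=\bigl(k+O(\log2k)\bigr)\log|\alpha|.
\]
By M\"obius inversion, the cyclotomic factor $\Phi_n=\Phi_n(\alpha,\beta)\in\Z$ of $u_n$ satisfies $\log|\Phi_n|\gg\varphi(n)\log|\alpha|$ for $n\ge n_0$.

A prime $p\mid\Phi_n$ does not divide $\alpha\beta$. Theorem~\ref{thm:forms}, applied to $(\alpha/\beta)^n$, gives $\ord_p\Phi_n\ll\log|\alpha|\log n$. Hence
\[
\sum_{p\mid\Phi_n}\log p\gg\frac{\varphi(n)}{\log n}.
\]
The primes dividing $n$ contribute at most $\log n$, and the others are congruent to $\pm1$ modulo $n$. Let $P$ be the largest of them. Counting the integers in these two classes gives $P\ge n^{3/2}$ for $n\ge n_0$. The Brun--Titchmarsh inequality then bounds the sum by $O(P/\varphi(n))$, and the result follows.
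\end{proof}

\section*{Acknowledgments.}
Correction factors, and their use together with a thin set of monomials in many variables, come from Zhang \cite{Zhang} and Pasten \cite{Pasten}. Approximate roots of high order go back to Stark and to Bombieri \cite{Bombieri}. The use of semistability as a zero estimate follows Faltings and W\"ustholz \cite{FW}, and the bundles of Lemma~\ref{lem:zero} are parabolic bundles in the sense of Mehta and Seshadri \cite{MS}. The design of Proposition~\ref{prop:aux} was suggested by Bogomolov's inequality. The binomial coefficients in \eqref{eq:config} play the part of Fel'dman's polynomials in Baker's theory.

\end{document}
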